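# The sharp density gap for Kähler–Ricci shrinkers and Fano fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every non-Gaussian complete Kähler–Ricci shrinker has Gaussian density at most $2/e$, with equality only for $\mathbb P^1\times\mathbb C^{n-1}$. More generally, $\mathbb P^k\times\mathbb C^{n-k}$ is the unique densest shrinker containing a compact $k$-dimensional subvariety. No curvature bound is assumed. We prove the same inequality for the weighted volume of smooth Fano fibration germs. Combined with the ordinary double point gap theorem, it answers a question of Sun and Zhang on the second largest weighted volume of a birational germ.

## 1. Results

A *Kähler–Ricci shrinker* is a complete connected Kähler manifold $(X,g,\omega)$ of complex dimension $n$ with a function $F$ such that $\operatorname{Ric}+\operatorname{Hess}F=g$. Normalize $F$ by $\operatorname{Scal}+|\nabla F|^2=2F$. The *Gaussian density* [CHI] is
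$$\Theta=\int_Xe^{-F}dV,\qquad dV=\frac{\omega^n}{(2\pi)^nn!},$$
and $\log\Theta$ is Perelman's entropy. The standard shrinker $\mathbb P^k\times\mathbb C^{n-k}$ has density
$$\theta_k=\frac{(k+1)^k}{k!\,e^k}.$$
This sequence is strictly decreasing: $\theta_0=1$, $\theta_1=2/e\approx0.736$, $\theta_2\approx0.609$.

**Theorem A.** *Let $X$ be a Kähler–Ricci shrinker, and let $k$ be the largest dimension of a compact complex subvariety of $X$. Then $\Theta\le\theta_k$, with equality if and only if $X$ is holomorphically isometric to the standard $\mathbb P^k\times\mathbb C^{n-k}$. In particular:*

1. *If $X$ is not the Gaussian shrinker $\mathbb C^n$, then $\Theta\le 2/e$, with equality only for $\mathbb P^1\times\mathbb C^{n-1}$.*
2. *Among compact shrinkers, $\mathbb P^n$ is the unique one of largest density.*

A *Fano fibration germ* $(\pi:X\to Y,o)$ is a projective surjection of normal varieties with $\pi_*\mathcal O_X=\mathcal O_Y$, $X$ klt and $-K_X$ $\pi$-ample, together with a point $o\in Y$. We take $Y$ affine, shrink it freely, and put $n=\dim X$ and $R_m=H^0(X,-mK_X)$. For a real valuation $v$ centered in $\pi^{-1}(o)$ with finite log discrepancy $A(v)$, set
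$$\mathbb W(v)=e^{A(v)}\int_0^\infty e^{-\tau}\lim_{m\to\infty}\frac{\dim R_m/\{s:v(s)\ge m\tau\}}{m^n}\,d\tau .$$
The *weighted volume* is $\mathbb W(\pi)=\inf_v\mathbb W(v)$; see [SZ, §6] and [HMQWZ]. Sun and Zhang ask for the second largest weighted volume of a birational germ in dimension $n$ [SZ, Question 6.6]. Put
$$\Theta_{\rm FIK}=\tfrac12(1+\sqrt2)\,e^{\sqrt2-2}\approx0.672,$$
the density of the Feldman–Ilmanen–Knopf shrinker on the blow-up of $\mathbb C^2$.

**Theorem B.** *Let $(\pi:X\to Y,o)$ be a Fano fibration germ.*

1. *If $X$ is smooth and $k=\dim\pi^{-1}(o)$, then $\mathbb W(\pi)\le e^n\theta_k$.*
2. *If $X$ is smooth and $\pi$ is birational but not an isomorphism over $o$, then $\mathbb W(\pi)\le e^n\Theta_{\rm FIK}$. Equality holds exactly for the blow-up of a smooth codimension-two subvariety of a smooth $Y$.*
3. *For $n\ge2$, the largest weighted volume of a birational germ is $e^n$, and the second largest is*
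$$e^n\Theta_{\rm FIK}\quad(2\le n\le6),\qquad 2e^n(1-1/n)^n\quad(n\ge7).$$

Part (3), and nothing else in this paper, uses the ordinary double point gap theorem. It says that a singular klt germ has normalized volume at most $2(n-1)^n$, with equality for the ordinary double point. This is due to Liu–Xu [LX] for $n=3$, and to the recent preprint [OA] in general.

**Previous results.** Carrillo–Ni [CN] and Yokota [Yo] proved $\Theta\le1$. Yokota proved a gap $\Theta\le1-\varepsilon(n)$ for non-Gaussian Ricci shrinkers, with a non-explicit constant; see [ChZ] for recent local versions. Kähler shrinker surfaces are classified (see [LW]), and densities of examples are tabulated in [CHI]. To my knowledge, the sharp Kähler constant was not known for any $n\ge3$. For Kähler–Einstein metrics, Theorem A(2) is Fujita's theorem [Fu]. An explicit lower bound for $\Theta$ is proved in [Zh]. When $\pi$ is the identity, the question of Sun and Zhang is the one settled in [OA].

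**Method.** Li–Miao [LM] and Li–Miao–Zhang [LMZ] prove sharp volume gaps by testing a stability inequality on a weighted blow-up of a minimal rational curve. They give weight $1$ to the normal directions $\mathcal O(1)$ and weight $2$ to the directions $\mathcal O$.

We start from a reinterpretation of these weights. On the total space of $\bigoplus\mathcal O_{\mathbb P^1}(a_i)$, a monomial section of a degree $d$ line bundle, with normal exponent $\beta$, satisfies
$$\operatorname{ord}_0+\operatorname{ord}_\infty=d+\sum(2-a_i)\beta_i .$$
In this model, their filtration is therefore the sum of two point filtrations, up to a shift. Averages of point filtrations make sense along any compact subvariety. This matters because a noncompact shrinker may contain no free rational curve. As in [LMZ], we treat equality through Okounkov bodies and Seshadri constants.

## 2. Leading exponents at a very general point

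A weighted basis $(s_i,\lambda_i)$ of a finite-dimensional space $V$ defines a filtration $\mathcal F^c=\operatorname{span}\{s_i:\lambda_i\ge c\}$, to which it is *adapted*. Any two filtrations have a common adapted basis. For a fixed integer $m\geq1$, the number
$$Q=\sum_i e^{-\lambda_i/m}$$
depends only on the filtration.

Let $Z$ be an irreducible subvariety of dimension $k\ge1$ in a connected complex $n$-manifold. Near a smooth point of $Z$, choose coordinates $(x',x'')\in\mathbb C^k\times\mathbb C^{n-k}$ with $Z=\{x''=0\}$. At a point $p\in Z$ of this chart, expand sections in $(x'-x'(p),x'')$.

Order $\mathbb N^n$ by total degree $|\alpha|$, breaking ties lexicographically. The *leading exponent* of a nonzero section is the least exponent in its expansion. It is additive under products, and its total degree is $\operatorname{ord}_p$.

**Lemma 1.** *Let $V\neq0$ be a finite-dimensional filtered space of holomorphic sections of a line bundle. For $p\in Z$ in the chart, outside countably many proper analytic subsets, there is an adapted weighted basis $(s_\alpha,\lambda_\alpha)_{\alpha\in D}$, with $D\subset\mathbb N^n$, such that $s_\alpha$ has leading exponent $\alpha$ and*
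$$\alpha\in D,\ i\le k,\ \alpha_i>0\quad\Longrightarrow\quad\alpha-e_i\in D\ \text{ and }\ \lambda_{\alpha-e_i}\ge\lambda_\alpha .$$

*Proof.* We use the differentiation argument of Ein–Küchle–Lazarsfeld [EKL]. Let $W$ be a step of the filtration, and fix $\alpha$. The sections of $W$ having no term below $\alpha$ at $p$ form the kernel of a matrix depending holomorphically on $p$. Choose $p$ where all these matrices, for all $W$ and $\alpha$, have locally constant rank.

Suppose $s\in W$ has leading exponent $\alpha$ at $p$, with $\alpha_i>0$ and $i\le k$. Center the coordinates at $p$. Then $s$ extends to a holomorphic family $s_c\in W$ such that $s_c(c+x',x'')$ has no term below $\alpha$. Differentiating at $c=0$ shows that
$$\partial_{c_i}s_c|_{c=0}+\partial_{x_i}s$$
has no term below $\alpha$. The second summand has leading exponent $\alpha-e_i<\alpha$. Hence so does the first, which belongs to $W$.

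Now take a basis adapted both to the filtration and to the flag defined by leading exponents. The leading exponents of $\mathcal F^c$ are exactly $\{\alpha:\lambda_\alpha\ge c\}$, so the assertion follows. ∎

A single point $p$ can be chosen for countably many filtered spaces. To the data of Lemma 1 we attach a probability density on $\mathbb R_+^n$:
$$\rho(u)=\frac{m^n}{Q}e^{-\lambda_\alpha/m}\quad\text{on }\frac{\alpha+[0,1)^n}{m}\quad(\alpha\in D),\qquad\rho=0\text{ elsewhere}.\tag{1}$$

## 3. An entropy inequality

For $u=(u',u'')\in\mathbb R_+^k\times\mathbb R_+^{n-k}$, let $|u|$ be the sum of the coordinates. Write $u'=r\sigma$ with $|\sigma|=1$. Then $du=d(r^k/k!)\,d\sigma\,du''$, where $d\sigma$ is the uniform probability measure on the simplex.

Call a bounded, compactly supported probability density $\rho$ *monotone* if $\Omega=\{\rho>0\}$ has the form $\{r<\ell(\sigma,u'')\}$ and $\rho$ is nondecreasing in $r$ on $\Omega$. By Lemma 1, the density (1) is monotone. Put
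$$J(\rho)=-\int\rho\,(\log\rho+|u|)\,du,$$
$$\Omega_\infty=\{|u'|<k+1\},\qquad \rho_\infty=\theta_k^{-1}e^{-k-|u''|}\mathbf 1_{\Omega_\infty}.$$

**Lemma 2.** *The following hold for monotone densities.*

(a) *$J(\rho)\le\log\theta_k$.*

(b) *If $J(\rho_m)\to\log\theta_k$, then $\rho_m\to\rho_\infty$ in $L^1$ and $\mathbf 1_{\Omega_m}\to\mathbf 1_{\Omega_\infty}$ in $L^1_{\rm loc}$.*

(c) *For $0<t\le\frac12$ we have $\int\rho^{1-t}e^{-t|u|}du\le\theta_{k,t}^{\,t}$, where $\theta_{k,t}$ is independent of $\rho$ and tends to $\theta_k$ as $t\to0$.*

*Proof.* The function $\psi(\ell)=\ell^ke^{-k\ell/(k+1)}/k!$ tends to zero at infinity and attains its maximum $\theta_k$ only at $\ell=k+1$. Let $\kappa$ be the probability measure $e^{-|u''|}d\sigma\,du''$, and put
$$\gamma=\mathbf 1_\Omega\, e^{-k\ell/(k+1)-|u''|},\qquad G=\int\gamma\,du=\int\psi(\ell)\,d\kappa\le\theta_k .$$
The mean of $r$ on $[0,\ell]$ with respect to $d(r^k)$ is $k\ell/(k+1)$. Since $\rho$ is nondecreasing, Chebyshev's integral inequality on each ray gives $\int\rho|u|\ge-\int\rho\log\gamma$. Thus
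$$J(\rho)\le\log G-\int\rho\log\frac{\rho}{\gamma/G}.$$
The last integral is a relative entropy, hence nonnegative. This proves (a).

In (b), we must have $G_m\to\theta_k$, and the relative entropies must tend to zero. The first fact gives $\ell_m\to k+1$ in $\kappa$-measure. This gives the convergence of $\Omega_m$ and, by Scheffé's lemma, $\gamma_m/G_m\to\rho_\infty$ in $L^1$. Pinsker's inequality gives $\|\rho_m-\gamma_m/G_m\|_1\to0$.

For (c), let $M_t(\ell)^t$ be the mean of $e^{-tr}$ on $[0,\ell]$ with respect to $d(r^k)$. Put $\gamma_t=\mathbf 1_\Omega M_t(\ell)e^{-|u''|}$ and $\theta_{k,t}=\sup_\ell\ell^kM_t(\ell)/k!$. The inequalities of Chebyshev and Hölder give
$$\int\rho^{1-t}e^{-t|u|}\le\int\rho^{1-t}\gamma_t^t\le\Big(\int\gamma_t\Big)^t\le\theta_{k,t}^{\,t}.$$
As $t\downarrow0$, the power mean $M_t(\ell)$ decreases to $e^{-k\ell/(k+1)}$. Also $M_t\le M_{1/2}=O(\ell^{-2k})$. Dini's theorem gives $\theta_{k,t}\to\theta_k$. ∎

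For the density (1), direct computation gives
$$J(\rho)=\log\frac Q{m^n}+\frac1{mQ}\sum_\alpha e^{-\lambda_\alpha/m}(\lambda_\alpha-|\alpha|)-\frac n{2m},\tag{2}$$
and (c) gives
$$\frac1{m^n}\sum_\alpha e^{-((1-t)\lambda_\alpha+t|\alpha|)/m}\le e^{n/m}\Big(\frac Q{m^n}\Big)^{1-t}\theta_{k,t}^{\,t}.\tag{3}$$

## 4. Proof of Theorem B

If $q\in\pi^{-1}(o)$, then [SZ, §6]
$$\mathbb W(\pi)\le(e/n)^n\,\widehat{\rm vol}(q,X),\tag{4}$$
with equality when $\pi$ is the identity. Indeed, for valuations centered at $q$, one bounds the quotients of $R_m$ by those of $\mathcal O_{X,q}$ and optimizes the scale of the valuation. In particular, a smooth germ with $k=0$ has $\mathbb W=e^n$.

Assume now that $X$ is smooth and $k\ge1$. If $Y$ is a point we allow the trivial valuation, which does not change the infimum. The next lemma follows the cone argument of [BLXZ].

**Lemma 3.** *Let $v_0,v_1$ be valuations of finite log discrepancy centered over $o$, and let $0<t<1$. There is another such valuation $w$ with*
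$$w(s)-mA(w)\ge(1-t)\big(v_0(s)-mA(v_0)\big)+t\big(v_1(s)-mA(v_1)\big)$$
*for all $m$ and all $s\in R_m$.*

*Proof.* The total space of $K_X$ is a crepant resolution of $C=\operatorname{Spec}\bigoplus R_m$, so $C$ is klt. Fix $M>\max_i A(v_i)$. The valuations
$$\tilde v_i\Big(\sum s_m\Big)=\min_m\{v_i(s_m)+m(M-A(v_i))\}$$
are centered at the vertex over $o$ and have log discrepancy $M$. Define graded sequences of ideals
$$\mathfrak a_j=\{(1-t)\tilde v_0\ge j\},\qquad\mathfrak b_j=\{t\tilde v_1\ge j\},\qquad\mathfrak c_j=\sum_{i=0}^j\mathfrak a_i\cap\mathfrak b_{j-i}.$$
For graded sequences primary to a klt point, Xu and Zhuang [XZ, Theorem 3.11] prove
$$\operatorname{lct}(\mathfrak c_\bullet)\le\operatorname{lct}(\mathfrak a_\bullet)+\operatorname{lct}(\mathfrak b_\bullet).$$
The right side is at most $(1-t)M+tM=M$. By [JM], applied on the resolution, some valuation $\tilde w$ computes the left side. Scale it so that $\tilde w(\mathfrak c_\bullet)=1$. Then $\tilde w$ is centered at the vertex and $A(\tilde w)\le M$. Applying $\tilde w(\mathfrak c_j)\ge j$ to high powers of $s$ gives
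$$\tilde w(s)\ge(1-t)\tilde v_0(s)+t\tilde v_1(s).$$

Let $w=\tilde w|_{\mathbb C(X)}$, and let $b$ be the value of $\tilde w$ on the zero section. Then $\tilde w(s)=w(s)+mb$ for $s\in R_m$. Also $A(w)+b\le A(\tilde w)$: pull back each simple normal crossing model over $X$ to the total space, add the zero section, and retract $\tilde w$ to that model. Hence $w(s)-mA(w)\ge\tilde w(s)-mM$, which proves the lemma. ∎

**Proof of (1).** For a subspace $V\subset R_m$, put
$$Q(V,v)=\int_0^\infty e^{-\tau}\dim\big(V/\{s\in V:v(s)\ge m\tau\}\big)\,d\tau .$$
If $V$ is finite-dimensional, then $Q(V,v)\le\sum e^{-v(s_i)/m}$ for every basis, with equality for a basis adapted to $v$. As $V$ exhausts $R_m$, this quantity increases to $Q(R_m,v)$.

The quotient $R_m/\{v\ge m\tau\}$ is spanned by monomials of degree $O(m(1+\tau))$ in fixed generators of $\bigoplus R_m$. After trivializing $K_X$ generically, these generators are rational functions on $X$. So the quotient has dimension $O(m^n(1+\tau)^n)$, and dominated convergence gives
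$$\mathbb W(v)=e^{A(v)}\lim m^{-n}Q(R_m,v).$$

Fix $v$ and a $k$-dimensional component $Z$ of $\pi^{-1}(o)$. Exhaust each $R_m$ by a sequence of finite-dimensional spaces $V$, filtered by $v$. Choose $p\in Z$ satisfying Lemma 1 for all of them. Apply Lemma 3 to $v$ and $\operatorname{ord}_p$, whose log discrepancy is $n$. Using the basis $s_\alpha$ and (3), we obtain
$$e^{A(w)}\frac{Q(V,w)}{m^n}\le e^{n/m}\Big(e^{A(v)}\frac{Q(V,v)}{m^n}\Big)^{1-t}(e^n\theta_{k,t})^t .$$
Let $V\uparrow R_m$ and then $m\to\infty$. This gives
$$\mathbb W(\pi)\le\mathbb W(v)^{1-t}(e^n\theta_{k,t})^t.$$
Taking the infimum over $v$ gives $\mathbb W(\pi)\le e^n\theta_{k,t}$. Now let $t\to0$. ∎

**Proof of (2).** If $k\ge2$, use (1) and $\theta_2<\Theta_{\rm FIK}$. If $k=1$, we use Ando's theorem in the local form of [AW, §4]. It says that near a one-dimensional fibre, a birational Fano–Mori contraction of a smooth variety is the blow-up of a smooth codimension-two subvariety of a smooth variety. It remains to compute $\mathbb W$ for this blow-up.

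Choose regular parameters $y_1,\dots,y_n$ at $o$ so that the center has ideal $I=(y_1,y_2)$. Then $R_m=I^m$ and $A_X(w)=A_Y(w)-w(I)$. Writing $\mathfrak a_c(w)\subset\mathcal O_Y$ for the valuation ideals, we get
$$\mathbb W(w)=e^{A_Y(w)}\int_0^\infty e^{-\tau}\lim_m m^{-n}\dim\frac{I^m}{I^m\cap\mathfrak a_{m\tau}(w)}\,d\tau .$$

We reduce to monomial valuations as in [Mu]. The ideals $\mathfrak a_j(w)$ have finite colength, so we may regard them as ideals of $\mathbb C[y]$. Their initial ideals form a graded sequence $\mathfrak b_\bullet$, and $\operatorname{lct}(\mathfrak b_\bullet)\le A_Y(w)$ by semicontinuity. This threshold is computed by a monomial valuation $v$ [JM, §8]. Scale $v$ so that $\mathfrak b_j\subset\mathfrak a_j(v)$ and $A_Y(v)\le A_Y(w)$. Since
$$\operatorname{in}(I^m\cap\mathfrak a_j(w))\subset I^m\cap\mathfrak a_j(v),$$
we have $\mathbb W(w)\ge\mathbb W(v)$.

For a monomial valuation with weights $\xi_i>0$,
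$$\mathbb W(v)=\int_{u\in\mathbb R_+^n,\ u_1+u_2\ge1}e^{-\sum\xi_i(u_i-1)}du .$$
This is convex in $\xi$ and symmetric in $\xi_1,\xi_2$, so we may take $\xi_1=\xi_2=a$. The integral is then
$$e^a(a^{-1}+a^{-2})\prod_{i\ge3}\frac{e^{\xi_i}}{\xi_i}.$$
Its minimum is $e^n\Theta_{\rm FIK}$, attained at $a=\sqrt2$ and $\xi_i=1$ for $i\geq3$. ∎

**Proof of (3).** Suppose $X$ has a singular point over $o$. Then (4) and the ordinary double point theorem give $\mathbb W(\pi)\le2e^n(1-1/n)^n$. The identity map of an ordinary double point attains this value.

Otherwise we may assume $X$ is smooth. Then either $\pi$ is an isomorphism near $o$ and $\mathbb W=e^n$, or (2) applies. Finally, $2(1-1/n)^n$ increases to $2/e$, and
$$2(5/6)^6<0.670<\Theta_{\rm FIK}<0.679<2(6/7)^7.\qquad∎$$

## 5. The inequality in Theorem A

### Standard facts

The function $F$ is proper and grows quadratically, and $X$ has polynomial volume growth [CZ]. Put $\nu=\Theta^{-1}e^{-F}dV$. The shrinker identities give
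$$\Delta F-|\nabla F|^2=2(n-F),\qquad\int F\,d\nu=n.\tag{5}$$
The volume form $\nu$ is a Hermitian metric on $L=-K_X$ with curvature $\omega$. The field $J\nabla F$ generates a compact torus $T$ of holomorphic isometries preserving $F$. We use two structure theorems.

**(S1)** [SZ, Theorem 3.1] There is a $T$-equivariant Fano fibration $\pi:X\to Y$ onto a normal affine cone with vertex $o$. The ring $\mathbb C[Y]$ is generated by homogeneous functions $y$, satisfying $\nabla F(y)=wy$ with weight $w>0$.

**(S2)** [XuZ, Theorems 1.2 and 1.8] Nonconstant homogeneous regular functions have weight at least $1$. If $j$ linearly independent ones have weight $1$, then $X$ splits off the Gaussian $\mathbb C^j$ holomorphically and isometrically. A Stein shrinker is Gaussian. (The last statement is also due to Conlon–Deruelle.)

Put $E=\pi^{-1}(o)$. The flow of $-\nabla F$ contracts $Y$ to $o$. It follows that $E$ contains all critical points of $F$, and that $T$-invariant holomorphic functions are constant. By semicontinuity of fibre dimension, $\dim E=k$. Every holomorphic function is constant on the compact connected set $E$.

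If $k=0$, then $X=Y$ is Stein, hence Gaussian. So assume $k\ge1$, and fix an irreducible $k$-dimensional subvariety $Z\subset E$.

Let $H_m$ be the span of the $T$-weight vectors among the holomorphic sections of $L^m$. These lie in $L^2(\nu)$; compare [LZ, Zh]. Indeed, if $\mathcal L_{\nabla F}s=as$, then by (5) the measure $\mu=|s|^2\nu$ satisfies
$$\mathcal L_{\nabla F}\mu=2\big(a+(m+1)(n-F)\big)\mu .$$
For a nonincreasing cutoff $\zeta\ge0$, Stokes' theorem gives
$$\int\zeta(F)\big((m+1)(F-n)-a\big)\,d\mu\le0.$$
Since $F$ is proper, letting $\zeta\uparrow1$ shows that $\mu$ is finite.

By Fourier decomposition, $H_m$ is dense in the space of holomorphic $L^2(\nu)$ sections. These are the $L^2$ holomorphic $L^{m+1}$-valued $n$-forms on a complete Kähler manifold, so the usual Bergman kernel asymptotics hold on compact sets [MM, Theorem 6.1.1].

We can therefore choose finite-dimensional $T$-invariant spaces $V_m\subset H_m$, and compact sets $K_m$ exhausting $X$ slowly enough, so that
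$$\frac{B_m}{m^n\Theta e^F}\to1,\qquad \frac{B_m}{(1+B_m)^{1+1/m}}\to1\qquad\text{uniformly on }K_m.\tag{6}$$
Here $B_m=\sum|s_i|^2$ for an orthonormal basis of $V_m$. Enlarging $V_m$, we also arrange that $V_m$ and $H_m$ have the same image in the finite-dimensional space $H^0(L^m\otimes\mathcal O_X/\mathcal I_E^{m^2+1})$. They then have the same $m^2$-jets at every point of $E$.

### Convexity

Fix $m$. For a basis $s_1,\dots,s_N$ of $V_m$ and $a\in\mathbb R^N$, put
$$\chi_a=\frac1m\log\Big(1+\sum e^{a_i}|s_i|^2\Big),$$
$$I(a)=\min\Big\{\int|h|^2e^{-\chi_a}d\nu:\ h\text{ holomorphic},\ h|_E=1\Big\}.$$

**Lemma 4.** *The function $\Lambda=-\log I$ is convex on $\mathbb R^N$.*

*Proof.* This is Berndtsson's argument [Be]. Restrict to a line with parameter $t$, and take all integrals against $e^{-\chi}\nu$. The $t$-derivatives of $\chi$ are bounded. So the space $\mathcal A$ of $L^2$ holomorphic functions is independent of $t$, and the minimizer $h$ varies smoothly.

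Let $\mathcal A_0\subset\mathcal A$ be the hyperplane of functions vanishing on $E$. Then $h\perp\mathcal A_0$ and $\dot h\in\mathcal A_0$, so
$$\dot I=-\int\dot\chi|h|^2.\tag{7}$$
Differentiating $h\perp\mathcal A_0$ shows that $\dot h$ is the projection of $\dot\chi h$ onto $\mathcal A_0$. We thus have an orthogonal decomposition
$$\dot\chi h=-(\dot I/I)h+\dot h+\eta,\qquad\eta\perp\mathcal A .$$
Consequently,
$$\ddot I=\|\dot\chi h\|^2-2\|\dot h\|^2-\int\ddot\chi|h|^2\le\frac{\dot I^2}I+\|\eta\|^2-\int\ddot\chi|h|^2 .$$

Let $\phi$ be a local weight of $\nu$, and let $f_i$ represent $s_i$ locally. Then
$$\phi+\chi=\frac1m\log\Big(e^{m\phi}+\sum e^{a_i}|f_i|^2\Big).$$
This is strictly plurisubharmonic on $X$; call its curvature form $\omega_t$. After putting $t=z+\bar z$, it is also plurisubharmonic jointly with $z$. Hence $\ddot\chi\ge|\bar\partial\dot\chi|^2_{\omega_t}$.

The function $\eta$ is the minimal solution of $\bar\partial\eta=h\bar\partial\dot\chi$. View functions as $L$-valued $n$-forms. Since $X$ admits a complete Kähler metric, the Hörmander–Demailly estimate [De] gives
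$$\|\eta\|^2\le\int|\bar\partial\dot\chi|_{\omega_t}^2|h|^2\le\int\ddot\chi|h|^2.$$
Thus $\ddot I\le\dot I^2/I$. ∎

### An optimal filtration

Let $b<\infty$ be the largest vanishing order of a nonzero element of $V_m$ at a point of $E$. Call a filtration with weights $\lambda_i\in[0,b]$ *admissible* if, in an adapted basis,
$$\Lambda(t\lambda)\le nt+O(1)\qquad(t\to\infty).$$
Changing the adapted basis changes $\sum e^{t\lambda_i}|s_i|^2$ by a factor bounded above and below uniformly for $t\ge0$. So the condition is independent of the basis. By Lemma 4 it is equivalent to
$$\Lambda(t\lambda)\le\Lambda(0)+nt\qquad\text{for all }t\ge0.\tag{8}$$

For every $p\in E$, the filtration by $\operatorname{ord}_p$ is admissible. Indeed, $\chi_{t\lambda}$ is uniformly bounded on the ball of radius $e^{-t/2}$ about $p$. Since $h(p)=1$, the submean inequality gives $I(t\lambda)\ge ce^{-nt}$.

Every filtration has an orthonormal adapted basis, and (8) defines a closed subset of $U(N)\times[0,b]^N$. Hence some admissible filtration minimizes $Q$. Call the minimum $Q_m$.

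Choose $p\in Z$ satisfying Lemma 1 for these minimizers, for all $m$. Let $(s_\alpha,\lambda_\alpha)_{\alpha\in D_m}$ be the resulting basis, and let $\rho_m$ be the density (1). This basis is also adapted to $\operatorname{ord}_p$. By Lemma 4, the weights $(1-\epsilon)\lambda_\alpha+\epsilon|\alpha|$ are admissible for $0\le\epsilon\le1$. Minimality at $\epsilon=0$ gives
$$\sum_\alpha e^{-\lambda_\alpha/m}(\lambda_\alpha-|\alpha|)\ge0 .$$
By (2) and Lemma 2(a),
$$\log\frac{Q_m}{m^n}-\frac n{2m}\le J(\rho_m)\le\log\theta_k.\tag{9}$$

### Comparison with the density

Now take an orthonormal weighted basis $(s_i,\lambda_i)$ adapted to the minimizer. The measure $\nu_0=(1+B_m)^{-1/m}\nu$ is $T$-invariant. Averaging over $T$ shows that
$$\int h\,d\nu_0=h|_E\cdot\nu_0(X)$$
for every holomorphic $h\in L^2(\nu_0)$. So $h=1$ attains $I(0)$. By (7) and (8),
$$\int\frac{\sum_i(\lambda_i/m)|s_i|^2}{1+B_m}\,d\nu_0\le n\,\nu_0(X)\le n.\tag{10}$$

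On $\{1,\dots,N\}\times K_m$, consider the measure and function
$$P_m=\frac{|s_i|^2}{B_m}\,\nu,\qquad \delta_m=\frac{\lambda_i}m-F.$$
The marginal of $P_m$ on $K_m$ is $\nu|_{K_m}$. Since $\lambda_i\ge0$, formulas (5), (6) and (10) give
$$\int \delta_m\,dP_m\le o(1),\qquad\int e^{-\delta_m}dP_m\le(1+o(1))\frac{Q_m}{\Theta m^n}.$$
Therefore
$$0\le\int(e^{-\delta_m}-1+\delta_m)\,dP_m\le(1+o(1))\frac{Q_m}{\Theta m^n}-1+o(1).\tag{11}$$
Together with (9), this proves $\Theta\le\theta_k$.

## 6. Equality in Theorem A

Suppose $\Theta=\theta_k$ with $k\ge1$. By (9) and (11), $Q_m/m^n\to\theta_k$, $J(\rho_m)\to\log\theta_k$, and the integral in (11) tends to zero. Lemma 2(b) gives
$$\rho_m\to\rho_\infty\ \text{ in }L^1,\qquad\mathbf 1_{\Omega_m}\to\mathbf 1_{\Omega_\infty}\ \text{ in }L^1_{\rm loc}.\tag{12}$$

**Step 1: the distribution of $F$.** Since the integral in (11) tends to zero, $\delta_m\to0$ in $P_m$-measure and $\int|e^{-\delta_m}-1|\,dP_m\to0$.

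By (6), the marginal of $e^{-\delta_m}P_m$ on the index $i$ is at most $(1+o(1))e^{-\lambda_i/m}/Q_m$. Its total mass tends to $1$. So it differs from the probability vector $(e^{-\lambda_i/m}/Q_m)_i$ by $o(1)$ in total variation. It follows that the law of $\lambda_i/m$ under this vector converges weakly to $F_*\nu$.

By (1), the same law is that of $-\log(\rho_mQ_m/m^n)$ under $\rho_m\,du$. By (12), it converges to the law of $k+|u''|$ under $\rho_\infty du$. Thus $F-k$ is distributed as a sum of $n-k$ independent standard exponential variables.

If $k=n$, then $F\equiv n$, and $X$ is a Kähler–Einstein Fano manifold of degree $(n+1)^n$. It is $\mathbb P^n$ by [Fu], with the Fubini–Study metric by [BM]. Assume from now on that $k<n$.

We have $\min F=k$ and $\nu\{F<k+\epsilon\}\asymp\epsilon^{n-k}$. Since $J\nabla F$ is a holomorphic Killing field, $F$ is Morse–Bott with complex critical submanifolds. Its minimum set therefore has a component of dimension $k$. Take this component as $Z$ and repeat Section 5, using algebraic étale coordinates in Lemma 1. Then (12) holds at a point $p$ of this $Z$.

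**Step 2: $\dim Y=n-k$.** Let $0\ne h\in\mathbb C[Y]$ have leading exponent $\beta=(\beta',\beta'')$ at $p$. Multiplication by $h^m$ preserves $H_m$. By our condition on $m^2$-jets,
$$\alpha\in D_m,\quad|\alpha|+m|\beta|\le m^2\quad\Longrightarrow\quad\alpha+m\beta\in D_m .$$
By (12), $\Omega_\infty+\beta\subset\Omega_\infty$ up to a null set. Hence $\beta'=0$, and $h$ does not vanish identically on the slice $\{x'=x'(p)\}$ near $p$.

The component of this algebraic slice through $p$ therefore dominates $Y$, so $\dim Y\le n-k$. All fibres have dimension at most $k$. Thus $\dim Y=n-k$ and $\pi$ is equidimensional.

**Step 3: a Seshadri bound.** We claim that every compact irreducible curve $\Gamma$ through $p$ satisfies
$$L\cdot\Gamma\ge(k+1)\operatorname{mult}_p\Gamma.$$
Otherwise, choose $a$ with $L\cdot\Gamma/\operatorname{mult}_p\Gamma<a<k+1$. Let $s\in V_m$ have order $d\ge am$ at $p$, and order $j$ at a general point of $\Gamma$.

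On the normalization of $\Gamma$, the $j$-jet of $s$ is a nonzero section of the pullback of $L^m\otimes\operatorname{Sym}^j\Omega^1_X$. It vanishes above $p$ to total order at least $(d-j)\operatorname{mult}_p\Gamma$. Embed the pullback of $\Omega_X^1$ in a sum of copies of one line bundle, of degree $c\ge0$. Then
$$(d-j)\operatorname{mult}_p\Gamma\le mL\cdot\Gamma+cj .$$
So $j\ge\epsilon m$ for a constant $\epsilon>0$ independent of $s$ and $m$.

The initial form of $s$ therefore has multiplicity at least $\epsilon m$ at a fixed point of $\mathbb P^{n-1}$, namely a tangent direction of $\Gamma$ at $p$. In each degree $d\in[am,(k+1)m]$, the set $D_m$ consequently omits at least $c'm^{n-1}$ exponents, with $c'>0$. This contradicts (12), because $\{|u|<k+1\}\subset\Omega_\infty$. The claim follows.

Let $G$ be the exceptional divisor of the blow-up of $p$. By the claim, $L-(k+1)G$ is nef over $Y$. Intersecting its $k$-th power with the strict transform of $Z$ gives
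$$L^k\cdot Z\ge(k+1)^k.\tag{13}$$

Also, $L-(k+\frac12)G$ is ample over $Y$. Apply openness of ampleness to the proper map $\operatorname{Bl}_{\rm diag}(X\times X)\to X\times Y$ near $(p,o)$. It shows that $-K_{X_y}$ has Seshadri constant greater than $k$ at a general point of a general fibre $X_y$. A smooth Fano $k$-fold with this property is $\mathbb P^k$ [BS]. In particular, $L^k\cdot X_y=(k+1)^k$.

**Step 4: $Y$ is smooth at $o$.** A homogeneous system of parameters gives a finite map $\varphi:Y\to\mathbb C^{n-k}$ with $\varphi^{-1}(0)=\{o\}$. Let $d$ be its degree.

The proper map $\varphi\circ\pi$ is equidimensional between smooth varieties, hence flat. So all its fibres have $L$-degree $d(k+1)^k$. By (13) and the ampleness of $L$ on $E$, the multiplicity $\mu$ of $Z$ in the fibre over $0$ is at most $d$.

Let $S$ be a transversal slice to $Z$ at a general point $q$. Then $\mu$ is the local degree of $\varphi\circ\pi|_S$. The germ $(Y,o)$ is normal, hence irreducible. So $(S,q)\to(Y,o)$ is finite and surjective, of degree $\mu/d\le1$. By normality it is an isomorphism.

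**Step 5: splitting.** Choose homogeneous functions $y_1,\dots,y_{n-k}$ that are local coordinates of $Y$ at $o$, with weights $w_i$. By Step 4 their differentials at $q$ are independent.

Differentiating $\nabla F(y_i)=w_iy_i$ at the critical point $q$ shows that the $w_i$ are the eigenvalues of $\operatorname{Hess}F$ on the complex normal space of $Z$. By (5),
$$2\sum w_i=\Delta F(q)=2(n-k).$$
By (S2), every $w_i$ equals $1$, and $X$ splits as $X'\times\mathbb C^{n-k}$.

The compact $k$-fold $Z$ must be $X'\times\{\mathrm{pt}\}$. Thus $X'$ is compact and is the general fibre of $\pi$, so $X'\cong\mathbb P^k$. Since $F$ is constant on $Z$, the metric on $X'$ is Kähler–Einstein, hence Fubini–Study [BM]. This completes the proof of Theorem A. ∎
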